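# On the kinetic limit and the thermalization of the Hubbard model in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hubbard model on the $d$-dimensional torus, with coupling $\lambda$ and a translation-invariant quasi-free initial state that may be far from equilibrium. We let $d\to\infty$ and then $\lambda\to0$. First, we prove that on times of order $\lambda^{-2}$ the energy distribution of the fermions obeys the nonlinear quantum Boltzmann equation, with an error $O(\lambda)$ on every bounded interval of kinetic time. Second, we prove that the convergence is uniform on the whole half-line $t\ge0$. Hence the system relaxes to the Fermi–Dirac distribution fixed by its density and energy, and stays close to it at all later times. The Hamiltonian contains no randomness and no reservoir, nothing is assumed about the state at positive times, and Slater determinants are admissible initial data.

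**Keywords.** Hubbard model, quantum Boltzmann equation, weak-coupling limit, thermalization.

## 1. Introduction

We consider spin-$\frac12$ fermions on the torus $\Lambda=(\mathbb Z/L\mathbb Z)^d$, where $L\ge3$ is odd. The Hilbert space is the fermionic Fock space over $\ell^2(\Lambda)\otimes\mathbb C^2$, and the Hamiltonian is

$$H=\sum_{x,y,\sigma}T_{xy}\,a^*_{x\sigma}a_{y\sigma}+\lambda\sum_x(n_{x\uparrow}-\nu)(n_{x\downarrow}-\nu).\tag{1.1}$$

Here $n_{x\sigma}=a^*_{x\sigma}a_{x\sigma}$, and $T$ is $(2d)^{-1/2}$ times the adjacency matrix. Its symbol is $\varepsilon(k)=\sqrt{2/d}\,\sum_i\cos k_i$. The number $\nu\in[0,1]$ is the density per spin. Subtracting it changes $H$ only by a constant and a multiple of the particle number.

We ask whether the reversible dynamics of $H$ produces an irreversible kinetic equation at weak coupling, and whether it drives the system to thermal equilibrium.

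### 1.1. Historical background on the weak-coupling limit

Since the work of Nordheim and of Uehling and Uhlenbeck, the occupation numbers of a weakly interacting Fermi gas have been expected to obey a Boltzmann equation with Pauli blocking. The relevant times are $t\sim\lambda^{-2}$.

Hugenholtz [19], Ho and Landau [18], and Benedetto, Castella, Esposito and Pulvirenti [3] studied terms of the perturbation series. Erdős, Salmhofer and Yau [15] obtained the equation assuming that a restricted form of quasi-freeness persists in time. Lukkarinen and Spohn [23] discuss the conjecture and the obstacles to its proof. Cárdenas and Chen [9] identified a collision operator in the leading correction to the dynamics near the Fermi ball. Analogous problems have been solved for nonlinear waves [11] and for hard spheres [12]. To our knowledge, no derivation on the kinetic time scale is available for a closed, deterministic system of fermions with pair interactions.

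Approach to equilibrium requires control of still longer times. It is well understood for small *local* perturbations of a free system [5, 24]. For translation-invariant interactions it is largely open; see [20].

### 1.2. The Hubbard model in high dimension

The scaling of $T$ in (1.1) is due to Metzner and Vollhardt [25]. As $d\to\infty$, the density of states tends to

$$\rho(\varepsilon)=(2\pi)^{-1/2}e^{-\varepsilon^2/2}.$$

This limit underlies dynamical mean-field theory (DMFT) [17, 2]. Related mathematical work includes the analysis of an approximate DMFT equation in [8] and the large-$d$ limit of the Bose–Hubbard dynamics in [16].

It is also a standard setting in which physicists study thermalization [26, 14, 27, 28]. The predicted equation for the occupation $f(\tau,\varepsilon)$, at kinetic time $\tau=\lambda^2t$, is

$$\partial_\tau f=Q(f),\tag{1.2}$$

where, with $f_i=f(\varepsilon_i)$ and $\rho_i=\rho(\varepsilon_i)$,

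$$Q(f)(\varepsilon_1)=2\pi\int\delta(\varepsilon_1+\varepsilon_2-\varepsilon_3-\varepsilon_4)\big[(1-f_1)(1-f_2)f_3f_4-f_1f_2(1-f_3)(1-f_4)\big]\rho_2\rho_3\rho_4\,d\varepsilon_2\,d\varepsilon_3\,d\varepsilon_4 .$$

Theorem 2.1 derives (1.2) from (1.1), with a rate. Theorem 2.2 shows that the approximation holds uniformly in time, and so proves thermalization at weak coupling.

Our argument resembles in outline that of Cárdenas, Miller and Pavlović [10]. They scale a Bose–Fermi mixture so that one component simplifies while the other stays fully quantum. They then reach a kinetic equation in two steps, passing through a closed self-consistent quantum system. The two arguments compare as follows.

- Our two components are a single site and the rest of the lattice. As $d\to\infty$, the rest becomes a Gaussian field, while the site keeps its interaction.
- The second step is a semi-classical limit in the time–frequency plane, with $\lambda^2$ in the role of Planck's constant. As in [10], which follows [4], we use a Fourier-based norm. It accommodates discontinuous data.
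- We also use a particle-hole representation and the propagation of commutator bounds. The number estimates of [10] have no analogue here, since a positive fraction of the particles collides on the kinetic time scale. We estimate truncated expectations instead.

### 1.3. Organization of this paper

Section 2 states the results. Sections 3–5 treat the limit $d\to\infty$ at fixed coupling. Section 6 proves estimates that are uniform in time and deduces Theorem 2.1. Section 7 proves Theorem 2.2. Appendix A contains the facts about (1.2) that we need.

## 2. Main Results

*Notations.*

- We write $X(t)=e^{itH}Xe^{-itH}$ and $\{X,Y\}=XY+YX$. The symbol $X^\#$ means $X$ or $X^*$. An omitted spin index is $\uparrow$.
- For a measure on $\mathbb R$, we set $\hat\mu(r)=\int e^{-i\varepsilon r}d\mu(\varepsilon)$ and $|\mu|_1=\sup_r(1+|r|)^{-1}|\hat\mu(r)|$.
- We set $\alpha(r)=\hat\rho(r)=e^{-r^2/2}$ and $w(r)=(1+|r|)^{-3}$. Note that $\int w=1$ and $w*w\le16w$.
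- Constants $C$, and those implicit in $O(\cdot)$, depend only on the function $f_0$ below.
- In the proofs, $|\lambda|\le1$ and times lie in an interval $[0,t_*]$. Constants $C_*$ may also depend on $t_*$ and on the number of operators in a formula.
- The symbol $o(1)$ denotes a quantity that vanishes as $d\to\infty$ at fixed $t_*$, uniformly in $L$, $\lambda$, sites and times.

### 2.1. The kinetic limit

**Assumption 1 (Initial data).** The function $f_0:\mathbb R\to[0,1]$ has bounded variation. The initial state $\omega$ is the gauge-invariant quasi-free state with

$$\omega(a^*_{y\sigma'}a_{x\sigma})=\delta_{\sigma\sigma'}f_0(T)_{xy},$$

and $\nu=f_0(T)_{00}$.

Let $\hat a_k=|\Lambda|^{-1/2}\sum_xe^{-ik\cdot x}a_x$. The energy distribution at time $t$ is the measure

$$\mu_t=\frac1{|\Lambda|}\sum_k\omega\big(\hat a_k^*(t)\hat a_k(t)\big)\,\delta_{\varepsilon(k)} .$$

Let $f$ be the global solution of (1.2) with datum $f_0$, given by Proposition A.1. We measure the error by

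$$\mathcal E(\lambda,t_0)=\limsup_{d\to\infty}\ \sup_L\ \sup_{0\le t\le t_0}\big|\mu_t-\rho f(\lambda^2t)\big|_1 .$$

**Theorem 2.1 (The kinetic limit).** *Under Assumption 1, there is $C>0$ such that for all $\lambda\ne0$ and $t_0>0$,*

$$\mathcal E(\lambda,t_0)\le C|\lambda|\exp(C\lambda^2t_0).$$

**Remark (Order of limits).** The dimension tends to infinity first, and our estimates are uniform in the volume. We do not treat fixed $d$, where the collision operator also conserves quasi-momentum.

### 2.2. Approach to equilibrium

By an *equilibrium* we mean a function $(1+e^{\beta\varepsilon-b})^{-1}$ with $\beta,b\in\mathbb R$, or the indicator of a half-line, of $\emptyset$ or of $\mathbb R$. By Proposition A.1, exactly one equilibrium $f_{\rm eq}$ has the same mass $\int\rho f_0$ and energy $\int\varepsilon\rho f_0$ as $f_0$.

**Theorem 2.2 (Uniform validity and thermalization).** *Under Assumption 1,*

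$$\lim_{\lambda\to0}\ \sup_{t_0>0}\ \mathcal E(\lambda,t_0)=0 .$$

*In particular,*

$$\lim_{\lambda\to0}\ \limsup_{t\to\infty}\ \limsup_{d\to\infty}\ \sup_L\ |\mu_t-\rho f_{\rm eq}|_1=0 .\tag{2.1}$$

**Corollary 2.3 (Local correlations).** *Let $M_t$ be a product of finitely many operators $a^\#_{0\sigma_i}(t+r_i)$, with fixed $r_i\ge0$. Let $M_{\rm eq}$ be the number obtained from Wick's rule when the only nonzero contractions are*

$$\langle a_\sigma^*(r')a_\sigma(r)\rangle=\widehat{\rho f_{\rm eq}}(r-r'),\qquad \langle a_\sigma(r)a_\sigma^*(r')\rangle=\big(\alpha-\widehat{\rho f_{\rm eq}}\big)(r-r').$$

*Then $|\omega(M_t)-M_{\rm eq}|$ vanishes in the iterated limit of (2.1).*

**Remark (Pure states).** If $f_0$ is the indicator of a bounded interval, then $\omega$ is a Slater determinant. The state remains pure, but its energy distribution and its on-site time correlations become thermal.

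**Remark (Fixed coupling).** In (2.1), the limit $t\to\infty$ precedes $\lambda\to0$. Thus, at a fixed small coupling, the distribution stays near $f_{\rm eq}$ forever. We do not prove that it has an exact limit at fixed $\lambda$.

### 2.3. Strategy of the proofs

The central object is the local Green function

$$G(t,s)=\omega\big(a_0^*(s)a_0(t)\big).$$

The Heisenberg equation reads

$$\partial_ta_{x\sigma}=-i(Ta_\sigma)_x+j_{x\sigma},\qquad j_{x\sigma}=-i\lambda(n_{x,-\sigma}-\nu)a_{x\sigma}.\tag{2.2}$$

Since $\{j_x,j_y^*\}=\delta_{xy}\lambda^2(n_{x\downarrow}-\nu)^2$, we have $\|\sum_xh_xj_x\|\le|\lambda|\,\|h\|_{\ell^2}$. Duhamel's formula and translation invariance therefore give

$$|G(t+r,t)-\hat\mu_t(r)|\le|\lambda||r|.\tag{2.3}$$

Also $G(t,t)=\nu$, because the particle number of each spin is conserved.

In the first step we switch off the interaction at the origin and show that the field there is asymptotically Gaussian. This yields a form of the DMFT equations. These equations and the cavity construction come from physics [17, 2], and we claim no novelty for them. We prove the version that we need.

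The second step contains the main new point. Anticommutators of the local field decay integrably in $t-s$, with constants independent of the time horizon. We prove this by a bootstrap that uses the decay of $\hat\rho$ and requires no decay of $G$ itself. Every memory integral in the equation for $G$ contains an anticommutator. That equation can therefore be closed in the supremum norm, with a relative error $O(\lambda)$ at all times.

Grönwall's inequality then gives Theorem 2.1. Theorem 2.2 follows from compactness and a Liouville theorem for (1.2).

## 3. Mean-Field Approximation I: Preliminaries

### 3.1. Lattice kernels

Let $\rho_d=|\Lambda|^{-1}\sum_k\delta_{\varepsilon(k)}$. It is the law of a normalized sum of $d$ independent, uniformly bounded variables of mean zero and variance one. Hence $\rho_d\to\rho$ weakly along any sequence $L=L_d$. Since $f_0$ is continuous almost everywhere,

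$$\hat\rho_d=\alpha+o(1),\qquad\hat\mu_0=F_0+o(1)\quad\text{on }[0,t_*],\qquad F_0:=\widehat{\rho f_0}.\tag{3.1}$$

We introduce two matrices with nonnegative entries and a function on $\Lambda$:

$$K=e^{t_*T},\qquad c_{xy}=\delta_{xy}+|f_0(T)_{xy}|,\qquad P=KcK\delta_0 .$$

**Lemma 3.1.** *We have $P(0)+(KP)(0)\le C_*$ and $\eta:=\max_{v\ne0}P(v)=o(1)$.*

*Proof.* For $0\le r\le6t_*$, the function $k_r=e^{rT}\delta_0$ is a product $\prod_i\ell(v_i)$ of one-dimensional kernels. Taylor expansion gives $\ell(0)\le1+C_*/d$, and $\ell(v)\le C_*d^{-1/2}$ for $v\neq0$. Positive definiteness gives $\ell\le\ell(0)$. Hence

$$k_r(0)\le C_*,\qquad k_r(v)\le C_*d^{-1/2}\quad(v\ne0).$$

The matrices $K$ and $c$ are symmetric convolutions, so they commute. Moreover $\|c\delta_0\|_2\le2$ and $\|k_r\|_2^2=k_{2r}(0)$. The first claim follows from the Cauchy–Schwarz inequality.

Let $O$ be the orbit of $v\ne0$ under permutations and reflections of the coordinates. If the coordinates of $v$ are not all equal, permutations give $|O|\ge d$. Otherwise reflections give $|O|\ge2^d$, because $L$ is odd. Since $P$ is constant on $O$,

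$$P(v)=\frac{\langle c\delta_0,K^21_O\rangle}{|O|}\le2\Big(|O|^{-2}\sum_{v',v''\in O}k_{4t_*}(v'-v'')\Big)^{1/2}\le C_*d^{-1/4}.\qquad\square$$

### 3.2. Truncated expectations

Denote the operators $a^\#_{x\sigma}$ by $b_p$. Functions of sites are evaluated at $p$ by using its site. For $X$ of parity $|X|$, put

$$D_pX=b_p^*X-(-1)^{|X|}Xb_p^* .$$

The $D_p$ are anticommuting graded derivations, and $D_pb_q=\delta_{pq}$.

For odd operators $X_i$, the truncated expectations $\kappa$ are defined by

$$\omega(X_1\cdots X_n)=\sum_\pi\operatorname{sgn}(\pi)\prod_{I\in\pi}\kappa\big((X_i)_{i\in I}\big).\tag{3.2}$$

The sum runs over partitions into blocks of even size. We set $\kappa=0$ for an odd number of arguments.

We use the forest formula of Brydges–Kennedy and Abdesselam–Rivasseau [7, 1]. It states that a polynomial $\Psi$ in variables $(h_{ij})_{i<j\le n}$ satisfies

$$\Psi(1)=\sum_{\mathfrak F}\int_{[0,1]^{\mathfrak F}}\Big(\prod_{ij\in\mathfrak F}\partial_{h_{ij}}\Psi\Big)\big(h^{\mathfrak F}(u)\big)\,du .$$

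Here $\mathfrak F$ runs over the forests on $\{1,\dots,n\}$. The number $h^{\mathfrak F}_{ij}(u)$ is the least $u_e$ on the path from $i$ to $j$, or zero if there is no path. The symmetric matrix $h^{\mathfrak F}(u)$ with unit diagonal is positive semidefinite.

**Lemma 3.2 (Tree bound).** *(1) For odd $X_1,\dots,X_n$,*

$$|\kappa(X_1,\dots,X_n)|\le\sum_{\mathfrak T}\sum_{(p_{e,i})}\ \prod_{e=ij\in\mathfrak T}c_{p_{e,i}\,p_{e,j}}\ \prod_{i=1}^n\Big\|\Big(\prod_{e\ni i}D_{p_{e,i}}\Big)X_i\Big\|.$$

*Here $\mathfrak T$ runs over the trees on $\{1,\dots,n\}$, and there is one index for each end of each edge.*

*(2) If $X$ is odd and $Y,Y'$ have definite parity, then*

$$|\omega(YXY')|\le\sum_{p,q}c_{pq}\|D_pX\|\big(\|D_qY\|\,\|Y'\|+\|Y\|\,\|D_qY'\|\big).$$

*Proof.* Let $X_1,\dots,X_n$ have definite parity, and expand them in monomials. Define $\Psi(h)$ by Wick's rule for $\omega(X_1\cdots X_n)$, multiplying every contraction between $X_i$ and $X_j$ by $h_{ij}$, where $h_{ii}=1$.

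Suppose $h=UU^{\mathsf T}$ with $U$ real. Take $n$ copies $a^{(l)}$ of the fermions, in the quasi-free state with density $f_0(T)\otimes1$. The map $a\mapsto\sum_lU_{il}a^{(l)}$ defines a $*$-homomorphism $\pi_i$, and $\Psi(h)$ is the expectation of $\pi_1(X_1)\cdots\pi_n(X_n)$. Hence

$$|\Psi(h)|\le\prod_i\|X_i\|.$$

Differentiation in $h_{ij}$, with $i<j$, selects one contraction. Up to a sign fixed by the parities, it replaces $X_i,X_j$ by $D_pX_i,D_qX_j$ and sums against $\omega(b_pb_q)$. Note that $|\omega(b_pb_q)|\le c_{pq}$.

If $h$ vanishes between the blocks of a partition, then $\Psi$ factorizes over the blocks, with the sign in (3.2). The forest formula therefore identifies $\kappa$ with the sum over trees. This proves (1).

For (2), use the three operators $Y,X,Y'$, with $h_{13}=1$ and $h_{12}=h_{23}=u\in[0,1]$. This matrix is positive semidefinite. At $u=0$ we have $\Psi=0$, since $X$ is odd. Now integrate the derivative in $u$. $\square$

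## 4. Mean-Field Approximation II: The Fluctuation Field

### 4.1. The cavity and its Gaussian copy

Let $W=\lambda(n_{0\uparrow}-\nu)(n_{0\downarrow}-\nu)$ and $H'=H-W$. Write $X'(t)=e^{itH'}Xe^{-itH'}$. Then

$$X(t)=V(t)^*X'(t)V(t),\qquad i\partial_tV=W'(t)V,\qquad V(0)=1.\tag{4.1}$$

Let $(\mathfrak h,\Omega)$ be the GNS space and vector of $\omega$. Denote by $\mathsf a,\mathsf a^*$ the annihilation and creation operators on the fermionic Fock space over $\mathfrak h$, and by $\langle\cdot\rangle$ the vacuum expectation. We use the particle-hole representation

$$\Phi(X)=\mathsf a^*(X\Omega)+\mathsf a(X^*\Omega).$$

These operators obey Wick's rule, and

$$\Phi(X)^*=\Phi(X^*),\qquad\langle\Phi(X)\Phi(Y)\rangle=\omega(XY),\qquad\{\Phi(X),\Phi(Y)\}=\omega(\{X,Y\}).$$

Put $\xi_{y\sigma}(t)=\Phi(a'_{y\sigma}(t))$. At equal times these fields satisfy the canonical anticommutation relations, so they have norm one. Both $H'$ and $\omega$ are invariant under spin flip and under a separate phase rotation of each spin. Thus only contractions of $\xi_{x\sigma}$ with $\xi^*_{y\sigma}$ can be nonzero, and they do not depend on $\sigma$.

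Let $\widetilde W(t)$ be $W$ with $a_{0\sigma}$ replaced by $\xi_{0\sigma}(t)$. Define

$$i\partial_t\widetilde V=\widetilde W(t)\widetilde V,\qquad\widetilde V(0)=1,\qquad\psi_{y\sigma}(t)=\widetilde V(t)^*\xi_{y\sigma}(t)\widetilde V(t).$$

The goal of this section is the following comparison.

**Proposition 4.1 (Gaussian approximation).** *Fix $n$. Let $M$ be a product of $n$ operators $a^\#_{x_i\sigma_i}(t_i)$, of which one is located at a site $y$ and the others at the origin. Let $\widetilde M$ be the same product with $a$ replaced by $\psi$. Then*

$$|\omega(M)-\langle\widetilde M\rangle|\le o(1)\,P(y).$$

The case $y=0$ is included. The factor $P(y)$ will let us sum errors over the lattice.

### 4.2. Commutator estimates

The next lemma is a weighted Lieb–Robinson bound for multiple commutators; compare [6].

**Lemma 4.2.** *Let $\theta_0,\dots,\theta_m\ge0$ be functions on $\Lambda$. Assume that $(K\theta_i)(v)\le\eta_i$ for all $v\ne0$ and $i\ge1$. Then*

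$$\sum_{p_0,\dots,p_m}\prod_{i=0}^m\theta_i(p_i)\,\|D_{p_0}\cdots D_{p_m}b'_q(t)\|\le C_*\,\eta_1\cdots\eta_m\,(K\theta_0)(q).$$

*Proof.* For nonempty $I\subset\{0,\dots,m\}$, form the same sum with only the indices in $I$. Let $N_I(t,v)$ be its maximum over the four $q$ at the site $v$.

The operators $a'_{v\sigma}(t)$ satisfy (2.2), except that the nonlinear term is absent at $v=0$. The Leibniz rule gives

$$N_I(t)\le N_I(0)+\int_0^t\Big[(T+3)N_I(s)+C\,1_{v\ne0}\sum_\pi\prod_{I'\in\pi}N_{I'}(s)\Big]ds,$$

where $\pi$ runs over the partitions of $I$ into two or three blocks. We claim that

$$N_I(t)\le C_*\Big(\prod_{l\in I\setminus\{i\}}\eta_l\Big)e^{tT}\theta_i\qquad\text{if } i\in I\text{ and }0\notin I\setminus\{i\}.$$

For $I=\{i\}$, this follows from $N_I(0)=\theta_i$ and the nonnegativity of the entries of $T$.

For larger $I$ we have $N_I(0)=0$, and we use induction. Each block $I'$ not containing $i$ satisfies $N_{I'}(s,v)\le C_*\prod_{l\in I'}\eta_l$ for $v\ne0$. The source term is therefore at most $C_*\big(\prod_{l\in I\setminus\{i\}}\eta_l\big)e^{sT}\theta_i$. Integrating it against $e^{(t-s)(T+3)}$ proves the claim. $\square$

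**Lemma 4.3.** *Let $X_0=b'_q(t)$ be located at $y$, and let $X_i=b'_{q_i}(t_i)$, $1\le i\le k$, be located at the origin. Then, for any order of the arguments,*

$$|\kappa(X_0,\dots,X_k)|\le C_*\eta^{k-1}P(y).$$

*Proof.* Fix a tree in Lemma 3.2(1) and root it at $X_0$. For $i\ne0$, let $k_i$ be the number of vertices of the subtree starting at $i$. Let $u_i(v)$ be the sum of the factors belonging to this subtree, with the index at $i$ on the edge towards the root located at $v$. We claim that

$$u_i\le C_*\eta^{k_i-1}K\delta_0 .$$

Assume this for the children $l$ of $i$, and put $\theta_l=cu_l$. Then $K\theta_l\le C_*\eta^{k_l-1}P$, which is at most $C_*\eta^{k_l}$ away from the origin. Lemma 4.2 with $\theta_0=\delta_v$ proves the claim for $i$, since $\sum_lk_l=k_i-1$. This argument also covers the leaves.

At the root, apply Lemma 4.2 with the weight of one child in the role of $\theta_0$. The result is $C_*\eta^{k-1}P(y)$. $\square$

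### 4.3. Proof of Proposition 4.1

Insert (4.1) and expand every $V$ and $\widetilde V$ in its Dyson series. At total order $m$ we obtain words of length $N\le n+4m$ in the fields $b'$, and the same words in their Gaussian copies. The total absolute weight of these words is at most $(8nt_*)^m/m!$. Each has one distinguished letter at $y$, and all its other letters are at the origin.

Fix a word and apply (3.2). The pairings give exactly the Gaussian expectation. Every other partition has a block of size at least four. By Lemmas 3.1 and 4.3, the two expectations thus differ by $o(1)P(y)$ for each fixed $N$.

Both expectations are also bounded by $C_*NP(y)$, with $C_*$ independent of $N$. For $\omega$, use Lemma 3.2(2), the Leibniz rule, and the bound $\|D_pb'_q(t)\|\le C_*K_{qp}$ from Lemma 4.2. For the Gaussian expectation, contract the distinguished letter first. Each contraction is at most $C_*P(y)$, and the remaining expectation is at most one in modulus.

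Dominated convergence in $m$ completes the proof. $\square$

## 5. Mean-Field Approximation III: The Effective Equations

From now on an omitted site index is the origin. Put

$$J_\sigma=-i\lambda(\psi^*_{-\sigma}\psi_{-\sigma}-\nu)\psi_\sigma,$$

and define kernels on $[0,t_*]^2$ by

$$g^-(t,s)=\langle\xi(s)^*\xi(t)\rangle,\qquad g^+(t,s)=\langle\xi(t)\xi(s)^*\rangle,\qquad g^R=1_{t\ge s}(g^++g^-).$$

Define $\Gamma^\pm$ and $\Gamma^R$ in the same way, with $J$ in place of $\xi$. In this section, products and adjoints of kernels are those of integral operators on $[0,t_*]$. Let

$$\Sigma=\Gamma^R(1-g^R\Gamma^R)^{-1}.$$

The inverse exists by the Volterra series, and $|\Sigma|\le C_*$. For a bounded function $z$ and $t\ge s$, set

$$\mathcal S[z](t,s)=\sum_{n\ge0}(-1)^n\int z\Big(t-s-\sum_{i=1}^n(t_i-s_i)\Big)\prod_{i=1}^n\Sigma(t_i,s_i)\,dt_i\,ds_i,\tag{5.1}$$

where the integral runs over $t\ge t_1\ge s_1\ge\dots\ge t_n\ge s_n\ge s$.

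**Proposition 5.1 (Effective equations).** *The following relations hold.*

1. $G(t,s)=\langle\psi(s)^*\psi(t)\rangle+o(1)$.
2. $(\partial_t+\partial_s)G=B+B^*+o(1)$, *where* $B=\Gamma^-(g^R)^*-\Gamma^Rg^-$.
3. $g^R-g^R\Gamma^Rg^R=\mathcal S[\alpha]+o(1)$ *for $t\ge s$, and* $G(t,0)=\mathcal S[F_0](t,0)+o(1)$.

We first record exact identities in the Gaussian model. Let $m$ be the operator of multiplication by $-i\lambda(\langle\psi_\downarrow^*\psi_\downarrow\rangle(t)-\nu)$.

**Lemma 5.2.** *We have*

$$\psi_\sigma(t)=\xi_\sigma(t)+\int_0^tg^R(t,u)J_\sigma(u)\,du.\tag{5.2}$$

*Moreover, let $\Theta$ be linear in $\mathsf a,\mathsf a^*$, with $\{\Theta,\xi_\sigma(u)\}=\delta_{\sigma\uparrow}q(u)$ and $\{\Theta,\xi_\sigma(u)^*\}=0$. Put $\Theta_s=\widetilde V(s)^*\Theta\widetilde V(s)$ and $q_s=q1_{[s,t_*]}$. Then, for $t\ge s$,*

$$\langle\{J(t),\Theta_s\}\rangle=\big((m-\Gamma^R)q_s\big)(t),\qquad\langle\{\psi(t),\Theta_s\}\rangle=\big(q_s+g^R(m-\Gamma^R)q_s\big)(t).\tag{5.3}$$

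*Proof.* Every $\Theta$ linear in $\mathsf a,\mathsf a^*$ satisfies

$$\partial_u\Theta_u=\sum_\sigma\Big(\{\Theta,\xi_\sigma(u)^*\}J_\sigma(u)+\{\Theta,\xi_\sigma(u)\}J_\sigma(u)^*\Big).$$

Indeed, at a given $u$ this holds for $\Theta=\xi^\#_\sigma(u)$. Both sides vanish if $\Theta$ anticommutes with these four fields, and the general case follows by linearity.

Taking $\Theta=\xi_\sigma(t)$ gives

$$\psi_\sigma(t)=\widetilde V(s)^*\xi_\sigma(t)\widetilde V(s)+\int_s^tg^R(t,u)J_\sigma(u)\,du.\tag{5.4}$$

The case $s=0$ is (5.2).

For $\Theta$ as in the statement, $\Theta_s=\Theta_t-\int_s^tq(u)J(u)^*du$. Also $\langle\{J(t),\Theta_t\}\rangle=m(t)q(t)$. This proves the first identity in (5.3). The second follows by taking the anticommutator of (5.4) with $\Theta_s$. $\square$

We use two choices of $\Theta$. The first is $\xi_y(s)^*$, for which $\Theta_s=\psi_y(s)^*$. The second is the annihilation part of $\xi_y(s)^*$, for which

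$$\langle\{X,\Theta_0\}\rangle=\langle\xi_y(s)^*X\rangle\qquad\text{for all }X .$$

In both cases $|q|\le C_*P(y)$, by Lemma 4.3.

*Proof of Proposition 5.1.* Part (1) is a case of Proposition 4.1. Since $G(t,t)=\nu$, it implies $m=o(1)$.

*Proof of (2).* By translation invariance, the hopping terms cancel in $(\partial_t+\partial_s)G$. Hence

$$(\partial_t+\partial_s)G(t,s)=\omega\big(a_0^*(s)j_0(t)\big)+\omega\big(j_0^*(s)a_0(t)\big).$$

The second kernel on the right is the adjoint of the first. By Proposition 4.1 and (5.2), the first is

$$\langle\xi(s)^*J(t)\rangle+\big(\Gamma^-(g^R)^*\big)(t,s)+o(1).$$

By (5.3) with the second choice of $\Theta$, we have $\langle\xi(s)^*J(t)\rangle=((m-\Gamma^R)g^-)(t,s)$. This proves (2).

*Proof of (3).* For $t\ge s$, let $Z(t,x)$ be one of the functions

$$\omega\big(\{a_x(t),a_0^*(s)\}\big),\qquad\omega\big(a_0^*\,a_x(t)\big),$$

with $s=0$ in the second case. Extend it by zero for $t<s$. Let $Y$ be the same function with $j_x$ in place of $a_x$, so that $\partial_tZ=-iTZ+Y$ for $t>s$.

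Translate $x$ to the origin, and apply Proposition 4.1 and (5.3) with $y=-x$. Since $P$ is even, we get

$$Z(\cdot,x)=(1-g^R\Gamma^R)q_s+o(1)P(x),\qquad Y(\cdot,x)=-\Gamma^Rq_s+o(1)P(x).$$

Eliminating $q_s$ yields

$$\partial_tZ(t)=-iTZ(t)-\int_s^t\Sigma(t,u)Z(u)\,du+E(t),\qquad|E(t,x)|\le o(1)P(x).$$

We iterate Duhamel's formula and evaluate at $x=0$. Since $\Sigma$ is scalar, the free propagators in each term combine into a single $e^{-iuT}$ with $0\le u\le t_*$. The terms containing $E$ sum to $o(1)$, because

$$|(e^{-iuT}E)(0)|\le o(1)(KP)(0).$$

The other terms sum to $\mathcal S[z](t,s)$, with $z(u)=(e^{-iuT}Z(s))(0)$. This function is $\hat\rho_d$ in the first case and $\hat\mu_0$ in the second. By (3.1), we may replace it by $\alpha$ and $F_0$, respectively.

Finally, for $x=0$ we have $q_s=g^R(\cdot,s)$ in the first case, and $Z(t,0)=G(t,0)$ in the second. $\square$

## 6. The Weak-Coupling Limit: Proof of Theorem 2.1

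We begin by writing (1.2) in Fourier variables. For $z,\zeta\in\mathbb C$, let

$$S(z,\zeta)=z^2(\bar\zeta-\bar z),\qquad R(z,\zeta)=S(z,\zeta)+S(\zeta-z,\zeta)=z^2\bar\zeta+\zeta^2\bar z-2\zeta|z|^2 .$$

Every term of $R$ contains $\zeta$ or $\bar\zeta$. For a function $F$, write $S_F(r)=S(F(r),\alpha(r))$. For a kernel $G$, write $S_G(t,s)=S(G(t,s),\alpha(t-s))$. Define $R_F$ and $R_G$ likewise.

If $0\le f\le1$ and $F=\widehat{\rho f}$, then $F\in L^2\cap L^\infty$, and $Q(f)=\mathcal I[f]-\gamma[f]f$, where

$$\mathcal I[f](\varepsilon)=\int e^{i\varepsilon r}S_F(r)\,dr,\qquad\gamma[f]=\mathcal I[f]+\mathcal I[1-f]=\int e^{i\varepsilon r}R_F(r)\,dr.\tag{6.1}$$

Thus (1.2) becomes

$$\partial_\tau F=\alpha*S_F-R_F*F.\tag{6.2}$$

The two-time version of the right-hand side is

$$\begin{aligned}\mathcal C[G](t,s)={}&\int_0^t\big[\alpha(v)S_G(t-v,s)-R_G(t,t-v)G(t-v,s)\big]dv\\&+\int_0^s\big[\alpha(v)S_G(t,s-v)-R_G(s-v,s)G(t,s-v)\big]dv.\end{aligned}\tag{6.3}$$

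For kernels bounded by one, the integrands are bounded by $C\alpha(v)$, and

$$|\mathcal C[G]-\mathcal C[G']|(t,s)\le C\sup_{[0,\max(t,s)]^2}|G-G'|.\tag{6.4}$$

### 6.1. Estimates uniform in time

**Proposition 6.1 (Closed equation).** *There are $\lambda_0,C>0$ with the following property. If $0<|\lambda|\le\lambda_0$, $t_*>0$ and $d\ge d_0(\lambda,t_*)$, then for all $L$ and all $t,s\in[0,t_*]$,*

$$\big|(\partial_t+\partial_s)G-\lambda^2\mathcal C[G]\big|\le C|\lambda|^3,\qquad|G(t,0)-F_0(t)|\le C\lambda^2e^{C\lambda^2t}.\tag{6.5}$$

The essential point is that $\lambda_0$ and $C$ do not depend on $t_*$. We choose $d_0$ so that all errors in Proposition 5.1 are at most $|\lambda|^3w(t_*)$.

**Lemma 6.2 (Decay of anticommutators).** *In the setting of Proposition 6.1, for $X,Y\in\{\xi^\#_\sigma,\psi^\#_\sigma:\sigma=\uparrow,\downarrow\}$,*

$$\|\{X(t),Y(s)\}\|\le Cw(t-s).\tag{6.6}$$

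*Moreover, for $t\ge s$,*

$$|\Gamma^R(t,s)|+|\Sigma(t,s)|+|g^R(t,s)-\alpha(t-s)|\le C\lambda^2w(t-s).\tag{6.7}$$

*Proof.* Let $A=\sup\alpha/w\ge1$. Let $t'\le t_*$ be maximal such that

$$|g^R(t,s)|\le2Aw(t-s)\qquad(0\le s\le t\le t').$$

We have $t'>0$, since $g^R(t,t)=1$ and $g^R$ is continuous on the closed triangle. In the next two steps all times lie in $[0,t']$.

*Step 1. From $g^R$ to $\Sigma$.* Fix $s$ and an odd operator $Y$. Suppose that $\|\{\xi^\#_\sigma(t),Y\}\|\le A'w(t-s)$ for all $t,\sigma,\#$. Let

$$A''=\sup_{t,\sigma,\#}\frac{\|\{\psi^\#_\sigma(t),Y\}\|}{w(t-s)}<\infty .$$

The Leibniz rule gives $\|\{J^\#_\sigma(u),Y\}\|\le3|\lambda|A''w(u-s)$. By (5.2) and $w*w\le16w$,

$$A''\le A'+96A|\lambda|A''.$$

Thus $A''\le2A'$ if $\lambda_0$ is small.

Apply this first to $Y=\xi^\#_\sigma(s)$, with $A'=2A$. Then apply it to $Y=\psi^\#_\sigma(s)$, with $A'=4A$. This proves (6.6) on $[0,t']$. The Leibniz rule in both arguments gives $|\Gamma^R|\le C\lambda^2w$. The Neumann series then gives $|\Sigma|\le C\lambda^2w$.

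*Step 2. From $\Sigma$ to $g^R$.* In (5.1), fix the lengths $r_i=t_i-s_i$ and put $u=t-s-\sum_ir_i$. The remaining variables range over a simplex of volume $u^n/n!$. Hence

$$|\mathcal S[z](t,s)-z(t-s)|\le\sum_{n\ge1}(C\lambda^2)^n\int_{r_i\ge0,\ u\ge0}\frac{u^n}{n!}|z(u)|\prod_iw(r_i)\,dr_i.\tag{6.8}$$

For $z=\alpha$, we have $u^n\alpha(u)/n!\le e^u\alpha(u)\le Cw(u)$. The right-hand side of (6.8) is then at most $C\lambda^2w(t-s)$, if $\lambda_0$ is small. Proposition 5.1(3) now gives (6.7) on $[0,t']$.

*Step 3. Conclusion.* For small $\lambda_0$, we have obtained $|g^R|\le\frac32Aw$ on $[0,t']$. By continuity, $t'=t_*$. $\square$

*Proof of Proposition 6.1.* Let $\chi_\sigma=\psi_\sigma-\xi_\sigma$. By (5.2) and Lemma 6.2,

$$\|\chi_\sigma(t)\|\le C|\lambda|,\qquad\|\{\chi^\#_\sigma(t),Y(s)\}\|\le C|\lambda|w(t-s)\tag{6.9}$$

for $Y$ as in (6.6). Together with Proposition 5.1(1) and (6.7), this gives

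$$g^-=G+O(\lambda),\qquad g^++g^-=\alpha(t-s)+O\big(\lambda^2w(t-s)\big).\tag{6.10}$$

In particular $g^-(t,t)=\nu+O(\lambda)$. Define the Wick-ordered field

$$J^0(t)=-i\lambda\big(\xi^*_\downarrow\xi_\downarrow(t)-g^-(t,t)\big)\xi_\uparrow(t).$$

Replace $\psi$ by $\xi$ in $J$, one factor at a time. Each resulting term of $J-J^0$ contains, besides $\lambda$, either a factor $\chi_\sigma^\#$ or the scalar $g^-(t,t)-\nu$. By (6.6), (6.9) and the Leibniz rule,

$$\|J-J^0\|\le C\lambda^2,\qquad\|\{(J-J^0)(t),Y(s)\}\|\le C\lambda^2w(t-s).$$

Thus, replacing $J$ by $J^0$ changes $\Gamma^-$ by $O(\lambda^3)$, and $\Gamma^R$ by $O(\lambda^3w(t-s))$.

Wick's rule gives

$$\langle J^0(s)^*J^0(t)\rangle=\lambda^2g^-(t,s)^2\,\overline{g^+(t,s)},\qquad\langle J^0(t)J^0(s)^*\rangle=\lambda^2g^+(t,s)^2\,\overline{g^-(t,s)}.$$

The first expression is $\lambda^2S(g^-,g^++g^-)$, and their sum is $\lambda^2R(g^-,g^++g^-)$. Using (6.10) and the form of $R$, we obtain

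$$\Gamma^-=\lambda^2S_G+O(\lambda^3),\qquad\Gamma^R=\lambda^21_{t\ge s}R_G+O\big(\lambda^3w(t-s)\big).$$

Insert these relations and (6.10) into Proposition 5.1(2). Each integral there contains $g^R$ or $\Gamma^R$, so each error is integrated against $w$. This proves the first bound in (6.5).

Since $\rho f_0$ has bounded variation, $|uF_0(u)|\le C$. By (6.8),

$$|\mathcal S[F_0](t,0)-F_0(t)|\le C\sum_{n\ge1}\frac{(C\lambda^2)^nt^{n-1}}{n!}\le C\lambda^2e^{C\lambda^2t}.$$

The second bound now follows from Proposition 5.1(3). $\square$

### 6.2. Proof of Theorem 2.1

Since $\mathcal E\le2$, we may assume $|\lambda|\le\lambda_0$. Take $t_*=2t_0+|\lambda|^{-1}$ and $d\ge d_0(\lambda,t_*)$. Let $F(\tau,\cdot)=\widehat{\rho f(\tau)}$.

*Step 1. An approximate solution.* Equation (6.2) and $|F|\le1$ give $|\partial_\tau F|\le C\,\alpha*|F|$. By Grönwall's inequality,

$$|\partial_\tau F|\le C,\qquad(1+|r|)|F(\tau,r)|\le Ce^{C\tau}.\tag{6.11}$$

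Put

$$\widetilde G(t,s)=F\big(\lambda^2\min(t,s),\,t-s\big).$$

Both $G$ and $\widetilde G$ are Hermitian kernels, so it suffices to consider $r=t-s\ge0$.

In $\mathcal C[\widetilde G](t,s)$, we replace the first argument of every $F$ by $\lambda^2s$. It changes by at most $\lambda^2v$, except in $R_{\widetilde G}(t,t-v)$, where it changes by $\lambda^2|r-v|$. That factor is multiplied by $\widetilde G(t-v,s)$, which is at most $Ce^{C\lambda^2t}(1+|r-v|)^{-1}$ by (6.11). The replacement therefore costs $C\lambda^2e^{C\lambda^2t}$.

Extending both integrals in (6.3) to infinity costs $Cw(s)$. The result is the right-hand side of (6.2) at $(\lambda^2s,r)$. Hence

$$\big|(\partial_t+\partial_s)\widetilde G-\lambda^2\mathcal C[\widetilde G]\big|\le C\lambda^4e^{C\lambda^2t}+C\lambda^2w(s).$$

*Step 2. Stability.* Let $D(t)=\sup_{[0,t]^2}|G-\widetilde G|$. Integrate along the segment from $(t-s,0)$ to $(t,s)$, and use (6.4) and (6.5). We find

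$$D(t)\le C\lambda^2e^{C\lambda^2t}+C|\lambda|^3t+C\lambda^2\int_0^tD(u)\,du.$$

Therefore $D(t)\le C|\lambda|e^{C\lambda^2t}$.

*Step 3. Conclusion.* For $t\le t_0$ and $0\le r\le|\lambda|^{-1}$, (2.3) gives

$$|\hat\mu_t(r)-F(\lambda^2t,r)|\le|\lambda|r+D(t+r).$$

For $r\ge|\lambda|^{-1}$, the left-hand side is at most $2\le2|\lambda|r$. Negative $r$ follow by conjugation. Thus

$$|\mu_t-\rho f(\lambda^2t)|_1\le C|\lambda|e^{C\lambda^2t}\qquad(0\le t\le t_0).\tag{6.12}$$

This proves the theorem. $\square$

## 7. Long Times: Proof of Theorem 2.2

Suppose that the first assertion fails. Then there are $\delta>0$ and sequences $\lambda_n\to0$, $d_n\to\infty$, $L_n$ and $t_n$ such that

$$|\mu_{t_n}-\rho f(\lambda_n^2t_n)|_1\ge\delta.\tag{7.1}$$

Since $\mathcal E$ is an upper limit in $d$, we may take $d_n$ as large as required in Section 6.2. Then (6.12) holds at $t_n$, and (6.5) holds on $[0,2t_n]$. By (6.12), $\lambda_n^2t_n\to\infty$.

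*Step 1. Compactness.* Set $s_n(\tau)=t_n+\tau\lambda_n^{-2}$ and

$$F_n(\tau,r)=G\big(s_n(\tau)+r,\,s_n(\tau)\big).$$

On any compact subset of $\mathbb R^2$, the times involved lie in $[0,2t_n]$ for large $n$. By (6.5), $F_n$ is uniformly Lipschitz in $\tau$. By (2.3), it lies within $|\lambda_nr|$ of $\hat\mu_{s_n(\tau)}(r)$. The latter is $1$-Lipschitz in $r$, because $0\le\mu_t\le\rho_d$ and $\int\varepsilon^2d\rho_d=1$.

A subsequence therefore converges locally uniformly to a function $F_\infty$. Since $\mu_t\le\rho_d$,

$$F_\infty(\tau,\cdot)=\widehat{\rho f_\infty(\tau)},\qquad0\le f_\infty\le1 .$$

*Step 2. Conserved quantities.* The mass of $\mu_t$ is constant. Conservation of $H$ gives

$$\Big|\int\varepsilon\,d\mu_t-\int\varepsilon\,d\mu_0\Big|\le|\lambda|\qquad\text{for all }t.$$

Second moments are uniformly bounded. Hence $f_\infty(\tau)$ has the mass and energy of $f_0$.

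*Step 3. The limiting equation.* For fixed $\tau,u,u'$, we have

$$G\big(s_n(\tau)+u,\,s_n(\tau)+u'\big)=F_n(\tau+\lambda_n^2u',\,u-u')\to F_\infty(\tau,u-u').$$

The integrands in (6.3) are dominated by $C\alpha(v)$. We can therefore pass to the limit in the integrated form of (6.5), and $F_\infty$ solves (6.2) for all $\tau\in\mathbb R$.

The right-hand side of (6.2) is locally Lipschitz in the supremum norm. By uniqueness, $f_\infty$ agrees, after any given time, with the solution of (1.2) started at that time. Thus $f_\infty$ solves (1.2) on the whole real line.

*Step 4. Conclusion.* Proposition A.1(3) gives $f_\infty\equiv f_{\rm eq}$. Hence $\hat\mu_{t_n}\to\widehat{\rho f_{\rm eq}}$ locally uniformly, which implies convergence in $|\cdot|_1$. By Proposition A.1(2), $\rho f(\lambda_n^2t_n)$ has the same limit. This contradicts (7.1).

Finally, (2.1) follows from the first assertion and Proposition A.1(2). $\square$

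*Proof of Corollary 2.3.* Here the constants may depend on the number of factors and on the $r_i$. By Proposition 4.1 and (6.9), for large $d$ the expectation $\omega(M_t)$ is given, up to $O(\lambda)$, by Wick's rule with contractions $g^\pm$. By (6.10) and (2.3), these contractions at $(t+r_i,t+r_j)$ are within $O(\lambda)$ of $\hat\mu_{t+r_j}(r_i-r_j)$ and $(\alpha-\hat\mu_{t+r_j})(r_i-r_j)$. Now apply (2.1). $\square$

## Appendix A. Analysis of the Boltzmann Equation

The entropy method and the two types of equilibria are familiar from the Boltzmann–Fermi–Dirac equation in $\mathbb R^3$ [13, 22]. We give a proof for (1.2). All functions $f$ below take values in $[0,1]$.

**Proposition A.1.**

1. *Every measurable $f_0$ generates a unique solution $f\in C^1([0,\infty);L^\infty)$ of (1.2). It conserves mass and energy.*
2. *Exactly one equilibrium $f_{\rm eq}$ has the mass and energy of $f_0$, and $f(\tau)\to f_{\rm eq}$ in $L^1(\rho)$ as $\tau\to\infty$.*
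3. *A solution defined for all $\tau\in\mathbb R$, with this mass and energy, equals $f_{\rm eq}$.*

*Proof. Step 1. Existence.* We have $Q(f)=(1-f)\mathcal I[f]-f\,\mathcal I[1-f]$. The map $\mathcal I$ is nonnegative, bounded and Lipschitz in $L^\infty$, since $\rho*\rho*\rho$ is bounded. Solve the equation with the arguments of $\mathcal I$ truncated to $[0,1]$. Its gain–loss form preserves $0\le f\le1$, so the truncation is inactive and the solution is global.

Introduce the finite measure

$$d\mathfrak m=2\pi\,\delta(\varepsilon_1+\varepsilon_2-\varepsilon_3-\varepsilon_4)\prod_{i=1}^4\rho_i\,d\varepsilon_i,$$

and put $X=(1-f_1)(1-f_2)f_3f_4$ and $Y=f_1f_2(1-f_3)(1-f_4)$. By symmetry,

$$\int\rho\,Q(f)\varphi=\frac14\int(X-Y)(\varphi_1+\varphi_2-\varphi_3-\varphi_4)\,d\mathfrak m.\tag{A.1}$$

The choices $\varphi=1$ and $\varphi=\varepsilon$ complete the proof of (1).

*Step 2. Entropy.* Let $\mathcal H(f)=-\int\rho\,[f\log f+(1-f)\log(1-f)]$. Use (A.1) with $\varphi=\log\frac{1-f+\delta}{f+\delta}$. Let $X_\delta,Y_\delta$ be $X,Y$ with $\delta$ added to each factor. For $0<\delta<\frac12$, the integrand satisfies

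$$(X-Y)\log\frac{X_\delta}{Y_\delta}\ge\frac{(X_\delta-Y_\delta)^2}{(1+\delta)^4}-C\delta|\log\delta| .$$

Integrating in time and letting $\delta\to0$ gives

$$\mathcal H(f(\tau_2))-\mathcal H(f(\tau_1))\ge\frac14\int_{\tau_1}^{\tau_2}\!\!\int(X-Y)^2d\mathfrak m\,d\tau\ge\frac1C\int_{\tau_1}^{\tau_2}\|Q(f)\|^2_{L^1(\rho)}\,d\tau.\tag{A.2}$$

*Step 3. Stationary solutions are equilibria.* If $Q(f)=0$, then (A.2) gives $X=Y$ almost everywhere. Let $U=\{0<f<1\}$.

Suppose $|U|>0$. For almost every $(\varepsilon_1,\varepsilon_2,\varepsilon_3)\in U^3$, the identity $X=Y$ forces $\varepsilon_1+\varepsilon_2-\varepsilon_3\in U$. Take $U_0\subset U$ of finite positive measure. The continuous nonzero function $1_{U_0}*1_{U_0}*1_{-U_0}$ then vanishes almost everywhere outside $U$. So $U$ contains an interval, up to a null set. Repeating the argument with this interval triples it about its center. Thus $U$ has full measure.

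It follows that $\mathcal I[f]$ and $\mathcal I[1-f]$ are positive and continuous, and that $f=\mathcal I[f]/\gamma[f]$. The continuous function $\varphi=\log\frac{1-f}f$ satisfies $\varphi_1+\varphi_2=\varphi_3+\varphi_4$, so it is affine.

Suppose next that $|U|=0$, so that $f=1_A$ for a set $A$. Then $XY=0$, and hence $Y=0$ almost everywhere. The set

$$O_A=\{\varepsilon:|A\cap(2\varepsilon-A)|>0\}$$

is open and contains the density points of $A$. The identity $Y=0$ shows that $O_A$ and $O_{A^c}$ are disjoint. Consequently, they agree with $A$ and $A^c$ up to null sets. By their definition, each then contains the midpoint of any two of its points. Being open, both are intervals. So $A$ is a half-line, $\emptyset$ or $\mathbb R$.

*Step 4. Degenerate case.* Suppose that $f$ has the mass and energy of $1_{\{\varepsilon<b\}}$. Then

$$\int(\varepsilon-b)\big(f-1_{\{\varepsilon<b\}}\big)\rho=0,$$

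and the integrand is nonnegative. Hence $f=1_{\{\varepsilon<b\}}$. The opposite half-line is treated in the same way, and for $\emptyset$ and $\mathbb R$ the mass alone determines $f$. This proves (2) and (3) whenever an indicator equilibrium has the given mass and energy. We now exclude that case.

*Step 5. Strong limits.* The entropy is bounded. By (A.2), there are times $\tau_n\to+\infty$ such that $f^{(n)}=f(\tau_n)$ satisfies $Q(f^{(n)})\to0$ in $L^1(\rho)$. In the setting of (3), we may instead take $\tau_n\to-\infty$. Passing to a subsequence, $f^{(n)}\to f_*$ weakly-$*$ in $L^\infty$.

The transforms $F_n=\widehat{\rho f^{(n)}}$ converge pointwise to $F_*=\widehat{\rho f_*}$. Dominated convergence on the right-hand side of (6.2) gives $Q(f_*)=0$. Since $f_*$ has the given mass and energy, Steps 3 and 4 show that $f_*=(1+e^{\beta\varepsilon-b})^{-1}$. In particular $\gamma[f_*]>0$. By (6.1), $\gamma[f^{(n)}]\to\gamma[f_*]$ uniformly.

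Put $h_n=f^{(n)}-f_*$ and $H_n=F_n-F_*$. The functions $|H_n|$ are bounded in $L^2$ and tend to zero pointwise, so they tend to zero weakly in $L^2$. Moreover,

$$\big|S_{F_n}+H_n^2\overline{H_n}\big|\le C(|F_*|+\alpha)\in L^2 .$$

Consequently,

$$\int\rho\,Q(f^{(n)})h_n=\int S_{F_n}\overline{H_n}\,dr-\int\rho\,\gamma[f^{(n)}]f^{(n)}h_n=-\int|H_n|^4dr-\int\rho\,\gamma[f_*]h_n^2+\delta_n,$$

where $\delta_n\to0$. The left-hand side tends to zero, and both integrals on the right have the same sign. Since $\gamma[f_*]>0$ and $|h_n|\le1$, we get $h_n\to0$ in $L^1(\rho)$. Hence $\mathcal H(f^{(n)})\to\mathcal H(f_*)$.

*Step 6. Conclusion.* The entropy density has second derivative at most $-4$, and its first derivative at $f_*$ is $\beta\varepsilon-b$. Every $f$ with the mass and energy of $f_*$ therefore satisfies

$$\mathcal H(f_*)-\mathcal H(f)\ge2\int\rho\,(f-f_*)^2.\tag{A.3}$$

This shows that $f_{\rm eq}=f_*$ is the only equilibrium with that mass and energy.

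By (A.2), $\mathcal H(f(\tau))$ is nondecreasing. If $\tau_n\to+\infty$, it converges to $\mathcal H(f_*)$, and (A.3) gives (2). If $\tau_n\to-\infty$, then $\mathcal H(f(\tau))\ge\mathcal H(f_*)$ for every $\tau$, and (A.3) gives (3). $\square$
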